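# Extremes of the Determinant Field and Fyodorov–Hiary–Keating Asymptotics for Random Matrix Ratios

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to tight fluctuations, the maximum of the determinant field of a pencil of independent complex Girko matrices. For the ratio $AB^{-1}$, the centered logarithmic potential of the eigenvalues on the Riemann sphere has maximum
$$\tfrac1{\sqrt2}\log n-\tfrac3{4\sqrt2}\log\log n+O_{\mathbb P}(1).$$
This is a two-dimensional form of the Fyodorov–Hiary–Keating prediction, and it appears to be new already for the spherical ensemble. The entries need a bounded density and finite moments, but only their first two moments must match the Gaussian ones. We treat linear combinations of any fixed number of matrices and also find the exact order of the right tail. The proof exposes the columns one at a time. The overlap between the remaining subspaces at two spectral parameters follows a logistic equation, which makes the field an approximate branching random walk down to the microscopic scale.

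## 1 Preliminaries

### 1.1 Matrix pencils and assumptions

Fix an integer $r\ge1$. We consider linear combinations of $r+1$ independent complex Girko matrices, that is, square matrices with i.i.d. centered entries of unit variance.

**Assumption 1.1.** The $n\times n$ matrices $A_n^{(0)},\dots,A_n^{(r)}$ are independent. The entries of $A_n^{(\nu)}$ are independent copies of a complex variable $\Xi_\nu$ whose law does not depend on $n$. Each $\Xi_\nu$ has a bounded density and finite moments of all orders, and
$$\mathbb E\,\Xi_\nu=0,\qquad \mathbb E|\Xi_\nu|^2=1,\qquad \mathbb E\,\Xi_\nu^2=0. \tag{1.1}$$

For $r=1$ these are the hypotheses of Vianna (2026). Represent the points of $\mathbb{CP}^r$ by unit vectors $z\in\mathbb C^{r+1}$, and put
$$A(z):=\sum_{\nu=0}^r z_\nu A_n^{(\nu)},\qquad H_n(z):=\log|\det A(z)|^2 .$$
When $r=1$, let $M_n:=A_n^{(0)}(A_n^{(1)})^{-1}$. At $z=(1,-\lambda)/\sqrt{1+|\lambda|^2}$ we have
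$$H_n(z)=\log\frac{|\det(M_n-\lambda)|^2}{(1+|\lambda|^2)^n}+\log|\det A_n^{(1)}|^2 . \tag{1.2}$$
The hard-edge determinant field of Vianna (2026) describes $\det A(z)$ in one window of radius $n^{-1/2}$. We study the largest value over all windows, whose number is of order $n^r$.

### 1.2 Notation

Let $\sigma$ be the unitarily invariant probability measure on $\mathbb{CP}^r$, and use the metric $d(z,w):=(1-|w^*z|^2)^{1/2}$. Then
$$\sigma\{w:d(z,w)^2\le u\}=u^r,\qquad 0\le u\le1. \tag{1.3}$$

The symbol $\mathbf z$ denotes a set of one or two points. Its *branching time* is $b:=0$ for one point and $b:=\log d(z,w)^{-2}$ for $\mathbf z=\{z,w\}$.

We write $\langle x\rangle:=(1+x^2)^{1/2}$ and repeatedly use
$$\langle x+u\rangle^\alpha\le C\langle x\rangle^\alpha\langle u\rangle^4,\qquad |\alpha|\le4. \tag{1.4}$$
For integers $0\le l\le N$, set $f_N(l):=\min(l,N-l)^{1/10}$.

We fix smooth functions $\chi,\omega_0$ with $\mathbf 1_{[0,\infty)}\le\chi\le\mathbf 1_{[-1,\infty)}$ and $\mathbf 1_{[0,1]}\le\omega_0\le\mathbf 1_{[-1,2]}$. A *Gaussian walk* has independent standard real Gaussian steps. Unless stated otherwise, the constants $c,C$ depend only on $r$ and the laws of the $\Xi_\nu$.

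## 2 Main results

### 2.1 The maximum of the determinant field

Define
$$m_n:=\log n!+\Big(\sqrt{2r}-\frac12\Big)\log n-\frac{3}{2\sqrt{2r}}\log\log n .$$

**Theorem 2.1 (Maximum of the determinant field).** *Let Assumption 1.1 hold.*

*(i) For every Borel set $\Omega\subset\mathbb{CP}^r$ with $\sigma(\Omega)>0$, the sequence $\sup_\Omega H_n-m_n$ is tight.*

*(ii) There are $c,C>0$ such that, for all $y\ge1$,*
$$c\,ye^{-\sqrt{2r}\,y}\le\liminf_{n\to\infty}\mathbb P(\max H_n>m_n+y)\le\limsup_{n\to\infty}\mathbb P(\max H_n>m_n+y)\le C\,ye^{-\sqrt{2r}\,y}.$$

**Proof.** We first write $H_n(z)$ as a random walk and state two estimates for it, which are proved in the appendices. We then prove the upper and lower bounds.

*Column decomposition.* For $0\le s\le n$, let $\mathcal G_s$ be generated by the first $n-s$ columns of all the matrices. Let $P_s(z)$ project onto the orthogonal complement of the first $n-s$ columns of $A(z)$. For fixed $z$, it has rank $s$ almost surely. For $s\ge1$, let $Q_s(z)$ be the squared norm of the image of the next column under $P_s(z)$. The Gram–Schmidt procedure gives $|\det A(z)|^2=\prod_sQ_s(z)$. Hence
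$$H_n=\log n!-\frac12\sum_{s=1}^n\frac1s+\sum_{s=1}^nX_s,\qquad X_s:=\log\frac{Q_s}{s}+\frac1{2s}. \tag{2.1}$$

The variance of $X_s$ is close to $1/s$, so we group the indices geometrically. For a large integer $K$, put
$$J:=\lfloor\log(n/K)\rfloor,\qquad s_j:=\lfloor ne^{-j}\rfloor,\qquad \Delta_j:=\sum_{s_j<s\le s_{j-1}}X_s,\qquad\Delta_*:=\sum_{s\le s_J}X_s .$$
Note that $s_j\ge Ke^{J-j}/2\ge e^{J-j+1}$. Let $\mathcal F_j:=\mathcal G_{s_j}$, and write $\mathbb E_j,\mathbb P_j$ for conditioning on $\mathcal F_j$. Define
$$\theta:=\Big(2r-\frac{3\log J}{J}\Big)^{1/2},\qquad V_j:=\theta j-\sum_{i=1}^j\Delta_i,\qquad L_j:=e^{\theta^2j/2-\theta V_j}.$$
We take $n$ so large that $\theta\ge1$. Since $\theta J=\sqrt{2r}J-\frac{3}{2\sqrt{2r}}\log J+o(1)$,
$$H_n-m_n=\Delta_*-V_J+O_K(1), \tag{2.2}$$
with a deterministic error. By the choice of $\theta$ and by convexity,
$$e^{\theta^2j/2}=e^{rj}J^{-3j/(2J)},\qquad 1\le J^{j/J}\le j+1\qquad(0\le j\le J). \tag{2.3}$$

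*Two estimates.* The first, proved in Appendix B, says that the increments are almost Gaussian. They are nearly equal at two points before the branching time, and nearly independent after it. Put $q:=\sqrt{2r}+1$.

**Lemma 2.2.** *For every $p\ge2$ there is $K_0$ such that the following holds for $K\ge K_0$, with $C$ depending on $p$ but not on $K$. For each $\mathbf z$ there are decreasing events $\mathcal R_j=\mathcal R_j(\mathbf z)\in\mathcal F_j$, with $\mathcal R_0$ certain and $\mathcal R_j(\{z,w\})\subset\mathcal R_j(\{z\})$, which satisfy the following for $1\le j\le J$.*

*(i) $\mathbb E_{j-1}e^{4q|\Delta_j(z)|}\le C_0$, where $C_0$ does not depend on $p$.*

*(ii) $\mathbb P_{j-1}(\mathcal R_{j-1}\setminus\mathcal R_j)\le Cs_j^{-p}$.*

*(iii) If $\mathbf z=\{z,w\}$ and $u>0$, then on $\mathcal R_{j-1}$,*
$$\mathbb P_{j-1}\big(|\Delta_j(z)-\Delta_j(w)|>ue^{(j-b)/2}\big)\le C(u^{-p}+s_j^{-p}).$$

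*(iv) Suppose that $F:\mathbb R^{\mathbf z}\to\mathbb R$ and its derivatives up to order three are bounded by $e^{q|x|_1}$. Let $g$ be a standard Gaussian vector. Then on $\mathcal R_{j-1}$,*
$$\big|\mathbb E_{j-1}\big[F\big((\Delta_j(z))_{z\in\mathbf z}\big)\mathbf 1_{\mathcal R_j}\big]-\mathbb EF(g)\big|\le C\big(e^{b-j}+s_j^{-1/2}\big).$$

*Moreover, $\mathbb E_J|\Delta_*(z)|\le CK$ and $\mathbb E_Je^{q\Delta_*(z)}\le C_K$.*

Write $\Lambda_{i,j}:=\prod_{z\in\mathbf z}L_j(z)/L_i(z)$. Part (i) and the Cauchy–Schwarz inequality give, for $1\le i\le j\le J$ and every event $\mathcal E$,
$$\mathbb E_{i-1}\Big[\Lambda_{i-1,j}\,\mathbf 1_{\mathcal E}\prod_{z\in\mathbf z}\langle V_j(z)-V_{i-1}(z)\rangle^4\Big]\le e^{C_1(j-i+1)}\,\mathbb P_{i-1}(\mathcal E)^{1/2}. \tag{2.4}$$
The constant $C_1$ does not depend on $p$. We now fix $p:=16(C_1+r+4)$. By part (ii),
$$\text{the right side of (2.4) is at most }Cs_i^{-r-4}\text{ when }\mathcal E=\mathcal R_{i-1}\setminus\mathcal R_i . \tag{2.5}$$

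The second estimate, proved in Appendix C, says that $V$ behaves like a Gaussian walk under the weight $L$, even on barrier events of small probability. For a path $W=(W_0,\dots,W_N)$, a *barrier functional with parameter $a\ge1$* is
$$\Phi(W):=\omega(W_N)\prod_{l=0}^N\chi(W_l-h_l),\qquad h_l\ge-a-f_N(l),$$
where $\omega$ is either $\omega_0$ or $\langle\cdot\rangle^{-4}$. Let $U(x)$ be the mean of $\Phi$ for a Gaussian walk started at $x$.

**Lemma 2.3.** *After enlarging $K_0$, the following holds with constants independent of $K\ge K_0$. Let $b\le i\le j\le J$ and $N=j-i$. For $z\in\mathbf z$, let $x_z$ be $\mathcal F_i$-measurable and put $W_l(z):=x_z+V_{i+l}(z)-V_i(z)$. On $\mathcal R_i(\mathbf z)$:*

*(a) For $|\alpha_z|\le4$,*
$$\mathbb E_i\Big[\Lambda_{i,j}\prod_z\langle W_N(z)\rangle^{\alpha_z}\Big]\le C(N+1)^4\prod_z\langle x_z\rangle^{\alpha_z}.$$

*(b) Put $\mathsf B:=\prod_za^2\langle x_z\rangle(N+1)^{-3/2}$. Then $\prod_zU(x_z)\le C\mathsf B$ and*
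$$\Big|\mathbb E_i\Big[\Lambda_{i,j}\prod_z\Phi(W(z))\Big]-\prod_zU(x_z)\Big|\le C\big(e^{b-i}+K^{-1/2}\big)\mathsf B .$$
*In particular, the conditional expectation is at most $C\mathsf B$.*

*Upper bound.* In this part we take $K=K_0$ and let constants depend on it. For $0\le k\le J$, let $\mathcal N_k$ be a maximal $e^{-k/2}$-separated set. Let $\mathcal N_{J+1}$ be a maximal $(7\sqrt n)^{-1}$-separated set. By (1.3), $|\mathcal N_k|\le Ce^{rk}$. Every $z\in\mathcal N_k$ with $k\ge1$ has a parent $\pi z\in\mathcal N_{k-1}$ within distance $e^{-(k-1)/2}$.

We first claim that
$$\max H_n\le\max_{\mathcal N_{J+1}}H_n+2. \tag{2.6}$$
Let $z_0$ be a maximizer. Some point of $\mathcal N_{J+1}$ is proportional to $z_0+u_0v$, where $v\perp z_0$ is a unit vector and $|u_0|\le(6\sqrt n)^{-1}$. The polynomial $\psi(u)=\det A(z_0+uv)/\det A(z_0)$ satisfies $|\psi(u)|\le(1+|u|^2)^{n/2}\le e^{1/2}$ for $|u|\le n^{-1/2}$. Schwarz's lemma gives $|\psi(u_0)-1|\le1/2$, and (2.6) follows.

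Fix $y\ge1$ and put $\beta_j:=-y-f_J(j)$. Define
$$\mathcal B_j(z):=\{V_l(z)\ge\beta_l-4\text{ for all }l\le j\},\qquad\mathcal C_j(z):=\mathcal B_{j-1}(z)\cap\{V_j(z)\le\beta_j+4\}.$$
For $l\le j$ we have $f_J(l)\le f_J(j)+f_j(l)$. Lemma 2.3(b), applied with $i=0$ and $x_z=-\beta_j$, therefore gives
$$\mathbb E\big[L_j\langle V_j-\beta_j\rangle^{-4}\mathbf 1_{\mathcal B_j}\big]\le C|\beta_j|(j+1)^{-3/2}. \tag{2.7}$$

Let $1\le i\le j$, and let $\mathcal E$ be an event with $\mathbb P_{i-1}(\mathcal E)\le\varepsilon$. On $\mathcal C_j$,
$$1=L_je^{\theta V_j-\theta^2j/2}\le CL_j\,e^{\theta\beta_j}e^{-rj}(j+1)^{3/2}\langle V_j-\beta_j\rangle^{-4}.$$
Use (1.4) to move the last factor to time $i-1$, noting that $|\beta_j-\beta_{i-1}|\le j-i+1$. Then apply (2.4), followed by (2.7) at time $i-1$. This yields
$$\mathbb P(\mathcal C_j(z)\cap\mathcal E)\le C\varepsilon^{1/2}e^{(C_1+1)(j-i)}\,e^{-rj}\,|\beta_j|e^{\theta\beta_j}. \tag{2.8}$$

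We use (2.8) in a chaining argument. Fix $1\le j\le J$. For $j\le k\le J+1$, put $c_k:=\sum_{k<k'\le J+1}e^{-(k'-j)/4}\le4$ and
$$\mathcal C_{j,k}(z):=\{V_l(z)\ge\beta_l-c_k\text{ for }l<j,\ \ V_j(z)\le\beta_j+c_k\}\subset\mathcal C_j(z).$$
Suppose that the walk of some point of $\mathcal N_{J+1}$ first falls below $\beta$ at time $j$. Then there is a least $k\ge j$ such that $\mathcal C_{j,k}(z)$ holds for some $z\in\mathcal N_k$.

If $k>j$, then $\mathcal C_{j,k-1}(\pi z)$ fails, so $\max_{l\le j}|V_l(z)-V_l(\pi z)|>e^{-(k-j)/4}$. Consequently, for some $i\le j$, the event
$$\mathcal E_i:=\mathcal R_{i-1}\cap\Big(\mathcal R_i^c\cup\big\{|\Delta_i(z)-\Delta_i(\pi z)|>\tfrac15e^{-(k-i)/4}\big\}\Big)$$
occurs, where $\mathcal R$ refers to the pair $\{z,\pi z\}$. This pair has $b\ge k-1$, and $s_i\ge e^{k-i}$. Lemma 2.2(ii) and (iii) give $\mathbb P_{i-1}(\mathcal E_i)\le Ce^{-p(k-i)/4}$.

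By (2.8), the probability of a first crossing at time $j$ is at most
$$C|\beta_j|e^{\theta\beta_j}\Big(1+\sum_{k>j}\sum_{i\le j}e^{r(k-j)+(C_1+1)(j-i)-p(k-i)/8}\Big)\le C|\beta_j|e^{\theta\beta_j}.$$
Summing over $j$, we find that $\mathcal B_J(z)$ holds for all $z\in\mathcal N_{J+1}$, except with probability $Cye^{-\theta y}$.

Finally, $\mathbb P_J(\Delta_*>y+V_J)\le Ce^{-(\theta+1)(y+V_J)}$. Since $\beta_J=-y$, (2.3) and (2.7) give
$$\mathbb P(\mathcal B_J,\ \Delta_*-V_J>y)\le Ce^{-\theta y}e^{-rJ}J^{3/2}\,\mathbb E\big[L_Je^{-(V_J+y)}\mathbf 1_{\mathcal B_J}\big]\le Cye^{-\theta y}e^{-rJ}.$$
Sum over $\mathcal N_{J+1}$ and use (2.2), (2.6) and $\theta\to\sqrt{2r}$. This proves the upper bound in (ii), and hence the upper half of (i).

*Lower bound.* Fix $y\ge0$ and large integers $j_0,K$, and put $\delta:=e^{-j_0/2}+K^{-1/2}$. Constants do not depend on these parameters, while $n$ is large in terms of them. Let
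$$N:=J-j_0,\qquad W_l(z):=y+V_{j_0+l}(z)-V_{j_0}(z),\qquad h_l:=f_N(l)-a_0,$$
with $a_0$ from (A.6). Define
$$Z_l(z):=\frac{L_{j_0+l}(z)}{L_{j_0}(z)}\prod_{l'=0}^l\chi\big(W_{l'}(z)-h_{l'}\big),\qquad Z(z):=Z_N(z)\,\omega_0(W_N(z)).$$
Let $\mathfrak u:=U(y)$ be the Gaussian mean of this barrier functional. By (A.6) and Lemma 2.3(b),
$$c\langle y\rangle J^{-3/2}\le\mathfrak u\le C\langle y\rangle J^{-3/2}.$$

Where $Z_l>0$ we have $W_l\ge f_N(l)-a_0-1$. Together with (2.3), this gives the deterministic bounds
$$Z_l\langle W_l\rangle\le Ce^{\theta y}e^{rl}e^{-f_N(l)/2}\min\Big\{1,\frac{(N-l+1)^{3/2}}{J^{3/2}}\Big\},\qquad Z\le Ce^{\theta y}e^{rN}J^{-3/2}. \tag{2.9}$$
The event $\mathcal R_{j_0}^c$ has probability at most $Cs_{j_0}^{-p}$. By (2.9), it contributes $o(J^{-3})$ to the first and second moments below, uniformly in the points. We omit these contributions.

On $\mathcal R_{j_0}(\{z\})$, Lemma 2.3(b) gives
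$$\mathbb E_{j_0}Z(z)=\mathfrak u\,(1+O(\delta)),\qquad\mathbb E_{j_0}\big[Z_l\langle W_l\rangle^{-4}\big]\le C\langle y\rangle(l+1)^{-3/2}. \tag{2.10}$$
We now integrate $\mathbb E[Z(z)Z(w)]$ over $\Omega\times\Omega$, according to the branching time $b$ of the pair. By (1.3), the pairs with $b>t$ have measure $e^{-rt}$.

*Pairs with $b\le j_0$.* Lemma 2.3(b) gives
$$\mathbb E[Z(z)Z(w)]\le\mathfrak u^2\big(1+Ce^{b-j_0}+CK^{-1/2}\big).$$
Splitting at $b=j_0/2$, we see that these pairs contribute at most $\mathfrak u^2(\sigma(\Omega)^2+C\delta)$.

*Pairs with $b>J$.* By (2.9) and (2.10), they contribute at most $Ce^{-rj_0}e^{\theta y}\langle y\rangle J^{-3}$.

*Pairs with $i-1<b\le i$, where $i=j_0+l$ and $1\le l\le N$.* We first work on $\mathcal R_i=\mathcal R_i(\{z,w\})$.

If $l\le N/2$, apply Lemma 2.3(b) from time $i$ to time $J$, with the constant barrier $-a_0-1$. It gives
$$\mathbb E_i[Z(z)Z(w)]\le CJ^{-3}\,Z_l(z)\langle W_l(z)\rangle\,Z_l(w)\langle W_l(w)\rangle .$$
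Bound the factor at $w$ by (2.9). By Lemma 2.3(a), the factor at $z$ has mean at most $C(l+1)^4\langle y\rangle$.

If $l>N/2$, Lemma 2.3(a) with exponents $-4$ and $0$ gives
$$\mathbb E_i[Z(z)Z(w)]\le C(N-l+1)^4\,Z_l(z)\langle W_l(z)\rangle^{-4}\,Z_l(w).$$
Bound the factor at $w$ by (2.9) and the factor at $z$ by (2.10). In both cases,
$$\mathbb E\big[Z(z)Z(w)\mathbf 1_{\mathcal R_i}\big]\le Ce^{\theta y}\langle y\rangle J^{-3}\,e^{rl}\,\big(1+\min(l,N-l)\big)^6e^{-f_N(l)/2}. \tag{2.11}$$

To treat $\mathcal R_i^c$, let $i'=j_0+l'$ with $1\le l'\le l$. By (1.4), (2.5) and (2.10),
$$\mathbb E\big[Z(z)\mathbf 1_{\mathcal R_{i'-1}\setminus\mathcal R_{i'}}\big]\le Cs_{i'}^{-r-4}\langle y\rangle\,l'^{-3/2}\le Ce^{-(r+1)(N-l')}\langle y\rangle J^{-3/2}.$$
The last step uses $l'(N-l'+1)\ge N$ and $s_{i'}\ge e^{N-l'}$. Multiply by the bound on $Z(w)$ in (2.9) and sum over $l'$. This gives
$$\mathbb E\big[Z(z)Z(w)\mathbf 1_{\mathcal R_i^c}\big]\le Ce^{\theta y}\langle y\rangle J^{-3}\,e^{rl}e^{-(N-l)}. \tag{2.12}$$
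The pairs under consideration have measure at most $Ce^{-r(j_0+l)}$. After multiplication by this measure, (2.11) and (2.12) are summable in $l$.

With $\bar Z:=\int_\Omega Z\,d\sigma$, we have proved
$$\mathbb E\bar Z=\sigma(\Omega)\,\mathfrak u\,(1+O(\delta)),\qquad\mathbb E\bar Z^2\le\mathfrak u^2\Big(\sigma(\Omega)^2+C\delta+Ce^{-j_0}\frac{e^{\theta y}}{\langle y\rangle}\Big). \tag{2.13}$$

It remains to include the two ends of the walk. For $u\ge1$, let $\bar Z'$ be the integral of $Z$ over those $z\in\Omega$ with $V_{j_0}(z)\le u$ and $\Delta_*(z)\ge-u$. We have $\mathbb E|V_{j_0}|\le Cj_0$ and $\mathbb E_J|\Delta_*|\le CK$. Markov's inequality and (2.10) give
$$\mathbb E(\bar Z-\bar Z')\le C(j_0+K)\,\mathfrak u/u . \tag{2.14}$$
If $\bar Z'>0$, then some $z\in\Omega$ has $V_J(z)\le u+2-y$ and $\Delta_*(z)\ge-u$. By (2.2),
$$\bar Z'>0\quad\Longrightarrow\quad\sup_\Omega H_n\ge m_n+y-2u-C_K . \tag{2.15}$$

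For (i), take $y=0$. By (2.13), (2.14) and the inequalities of Chebyshev and Markov,
$$\mathbb P(\bar Z'=0)\le\frac{C\delta}{\sigma(\Omega)^2}+\frac{C(j_0+K)}{u\,\sigma(\Omega)}.$$
This is arbitrarily small if we choose $j_0,K$ large and then $u$ large. Together with (2.15), it completes the proof of (i).

For (ii), take $\Omega=\mathbb{CP}^r$ and fix $j_0,K,u$, independently of $y$, so that $\mathbb E\bar Z'\ge\mathfrak u/2$. Then
$$\mathbb P(\bar Z'>0)\ge\frac{(\mathbb E\bar Z')^2}{\mathbb E\bar Z^2}\ge c\langle y\rangle e^{-\theta y}.$$
The lower bound in (ii) follows from (2.15) after shifting $y$ by a constant. ∎

### 2.2 The logarithmic potential of the spectrum

Let $r=1$, and identify $\mathbb{CP}^1$ with the unit sphere $\mathbb S^2\subset\mathbb R^3$. Let $x_1,\dots,x_n\in\mathbb S^2$ be the images of the eigenvalues of $M_n$ under inverse stereographic projection. Their centered logarithmic potential is
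$$\Psi_n(x):=\sum_{i=1}^n\log\|x-x_i\|-n\Big(\log2-\frac12\Big),$$
which has zero $\sigma$-average. For Gaussian entries, the points have joint density proportional to $\prod_{i<j}\|x_i-x_j\|^2$. This Coulomb gas is the spherical ensemble (Krishnapur, 2009).

**Theorem 2.4 (Maximum of the potential).** *Let Assumption 1.1 hold with $r=1$. For every Borel set $\Omega\subset\mathbb S^2$ of positive area, the sequence*
$$\sup_\Omega\Psi_n-\frac1{\sqrt2}\log n+\frac3{4\sqrt2}\log\log n$$
*is tight. In particular, this holds for the spherical ensemble.*

**Proof.** By (1.2) and the formula for the chordal distance, $H_n-2\Psi_n$ is constant on the sphere. Hence $2\Psi_n=H_n-\int H_n\,d\sigma$. By Theorem 2.1 and (2.1), it suffices to show that $\sum_s\bar X_s$ is tight, where $\bar X_s:=\int X_s\,d\sigma$.

Take $K=K_0$. The terms with $s\le s_J$ have a sum bounded in $L^1$. For $s>s_J$ we use the quantities $\iota_s\le1/s$ and $\rho_s\le1$ of Appendix B. The bounds (B.5) fail with probability at most $C/s$, so
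$$\mathbb E\iota_s\le C(n^{-1}+s^{-2}),\qquad\mathbb E\rho_s\le C\min\Big\{1,\frac{s}{n\,d(z,w)^2}\Big\}+\frac Cs .$$
By (B.2) and (1.3),
$$\mathbb E\big|\mathbb E[\bar X_s\mid\mathcal G_s]\big|\le C(n^{-1}+s^{-3/2}),\qquad\mathbb E\bar X_s^2\le C\Big(\frac{1+\log(n/s)}{n}+s^{-3/2}\Big).$$
Both right-hand sides have bounded sums over $s\le n$. Thus the predictable part of $\sum_{s>s_J}\bar X_s$ is bounded in $L^1$, and its martingale part is bounded in $L^2$. ∎

**Remark 2.5.** Fyodorov, Hiary and Keating (2012) predicted the order of the maximum, including its $\log\log$ correction, for Haar unitary matrices and for the zeta function. In the unitary case, the leading term is due to Arguin, Belius and Bourgade (2017), and the second term to Paquette and Zeitouni (2018). Chhaibi, Madaule and Najnudel (2018) proved tightness, and Paquette and Zeitouni (2025) proved convergence in law. For Wigner matrices, Bourgade, Lopatto and Zeitouni (2025) found the leading term.

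In two dimensions, the leading term was obtained by Lambert (2020) for the Ginibre ensemble, by Lambert, Leblé and Zeitouni (2024) for Coulomb gases, and by Cipolloni and Landon (2025) for i.i.d. matrices. Cipolloni and Landon (2026) also proved convergence to Gaussian multiplicative chaos for i.i.d. matrices. We know of no earlier determination of the $\log\log n$ term, or of tightness, for a two-dimensional Coulomb gas or for a non-Hermitian matrix model with general independent entries.

For ratios, Chafaï, García-Zelada and Xu (2025, Section 1.2.5) asked for an asymptotic analysis of the characteristic polynomial. Their later paper (2026) gives singular central limit theorems, and Vianna (2026) gives the microscopic limit at the origin. Theorems 2.1 and 2.4 describe its extreme values. We do not prove convergence in law of the maximum, and we do not treat a single matrix $A-\lambda I$, whose columns are not centered.

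**Remark 2.6.** Expanding a single determinant into column distances is classical; see Nguyen and Vu (2014), who follow Girko. Barrier first and second moments go back to Bramson (1978). Our arrangement of them follows Chhaibi, Madaule and Najnudel (2018) and Arguin, Bourgade and Radziwiłł (2020, 2023). The new ingredient is the joint evolution of the column distances at different spectral parameters, expressed by (B.4). The proof uses no local law and no determinantal formula.

## Appendix A. The quadratic-form, small-ball and ballot inputs

*Quadratic forms.* Let $\mathbf x$ have independent coordinates, each distributed as one of the $\Xi_\nu$. For every deterministic matrix $M$ and $t\ge2$,
$$\|\mathbf x^*M\mathbf x-\operatorname{tr}M\|_{L^t}\le C_t\|M\|_{\mathrm{HS}}; \tag{A.1}$$
see Bai and Silverstein (2010, Lemma B.26). In particular, $\|\mathbf x^*M\mathbf x\|_{L^t}\le C_t\operatorname{tr}M$ when $M\ge0$. For Hermitian $M,M'$, direct expansion using (1.1) gives
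$$\operatorname{Cov}(\mathbf x^*M\mathbf x,\mathbf x^*M'\mathbf x)=\operatorname{tr}MM'+\sum_k(\mathbb E|\mathbf x_k|^4-2)M_{kk}M'_{kk}. \tag{A.2}$$

*Small balls.* A column $\mathbf a$ of $A(z)$ has independent coordinates. Their density $\varphi$ is bounded uniformly in $z$, since some $|z_\nu|^2\ge1/(r+1)$. For every deterministic orthogonal projection $P$ of rank $s\ge1$,
$$\mathbb P(\|P\mathbf a\|^2\le\varepsilon s)\le(C\varepsilon)^s . \tag{A.3}$$

We recall the argument, which is due to Ball; see also Livshyts, Paouris and Pivovarov (2016). The geometric Brascamp–Lieb inequality (Barthe, 1998) applies to unit vectors $u_k$ in a complex Euclidean space $E$ and weights $c_k>0$ with $\sum c_ku_ku_k^*=I_E$. For nonnegative functions $g_k$, it states that
$$\int_E\prod_kg_k(u_k^*v)^{c_k}\,dv\le\prod_k\Big(\int_{\mathbb C}g_k\Big)^{c_k}.$$
Take $E=\ker P$, $c_k=1-P_{kk}$, $u_k=(I-P)e_k/\sqrt{c_k}$ and $g_k(t)=\varphi(y_k+\sqrt{c_k}\,t)^{1/c_k}$. An index with $c_k=0$ contributes a factor at most $\|\varphi\|_\infty$. The density of $P\mathbf a$ at $y$ is then at most
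$$\prod_k\|\varphi\|_\infty^{1-c_k}c_k^{-c_k}\le(e\|\varphi\|_\infty)^s .$$
Multiplying by the volume $(\pi\varepsilon s)^s/s!$ proves (A.3).

*Ballot estimates.* For a Gaussian walk $W$ started at $x\ge0$, and for $u\ge0$,
$$\mathbb P\Big(\min_{l\le N}W_l\ge0,\ W_N\in[u,u+1]\Big)\le\frac{C(1+x)(1+u)}{(N+1)^{3/2}}; \tag{A.4}$$
see Aïdékon and Shi (2014, Section 2). We need two consequences.

First, for $a\ge1$ and all real $x,u$,
$$\mathbb P\big(W_l\ge-a-f_N(l)\text{ for }0\le l\le N,\ W_N\in[u,u+1]\big)\le\frac{C(a+|x|)(a+|u|)}{(N+1)^{3/2}}. \tag{A.5}$$
If the minimum of the walk is at least $-a$, this follows from (A.4). Otherwise the minimum is attained at some time $l$ and lies in $[-a-v-1,-a-v)$, for an integer $0\le v\le f_N(l)$. Apply (A.4) before and after time $l$, sum over $v$, and use
$$\sum_{l=0}^N\frac{(1+f_N(l))^3}{(l+1)^{3/2}(N-l+1)^{3/2}}\le\frac C{(N+1)^{3/2}}.$$

Second, there is $a_0\ge1$ such that, for $x\ge0$ and $N\ge(x+3)^2$,
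$$\mathbb P\big(W_l\ge f_N(l)-a_0\text{ for }0\le l\le N,\ W_N\in[0,1]\big)\ge c(1+x)N^{-3/2}. \tag{A.6}$$
The reflection principle for Brownian motion gives this lower bound for the event $\{\min_lW_l\ge-1,\ W_N\in[0,1]\}$. On that event, $W_l<f_N(l)-a_0$ is possible only when $f_N(l)>a_0-1$. By (A.4), the probability of such a dip is at most $C(1+x)$ times the part of the preceding sum over these $l$. For large $a_0$, this is less than half of the lower bound.

## Appendix B. Evolution of the column projections

This appendix proves Lemma 2.2.

*One column.* Fix $s$ and condition on $\mathcal G_s$. Write $Y=O_*(a)$ if, for each $t$, the conditional $L^t$ norm of $Y$ is at most $C_ta$ once $s$ is large in terms of $t$. Only finitely many values of $t$ are used, and they determine $K_0$.

Unprimed symbols refer to $z$ and primed symbols to $w$. Choose the phase of $w$ so that $\gamma:=w^*z\ge0$; then $\gamma^2=1-d^2$, where $d=d(z,w)$. Stack the next columns of the $r+1$ matrices into a vector $\mathbf x$. The next column of $A(z)$ is $T\mathbf x$, where $T=z^\top\otimes I_n$. We have $TT^*=I$ and $TT'^*=\gamma I$. Put
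$$v:=PT\mathbf x,\qquad\Pi:=T^*PT,\qquad\tau:=\operatorname{tr}PP',\qquad\rho_s:=\frac{\gamma^2\tau}s,\qquad I_s:=\sum_kP_{kk}^2,\qquad\iota_s:=\frac{I_s}{s^2}.$$
The matrix $\Pi$ is a projection of rank $s$, and $Q=\|v\|^2=\mathbf x^*\Pi\mathbf x$. Moreover $\operatorname{tr}\Pi\Pi'=s\rho_s$, $\sum_k\Pi_{kk}^2\le I_s\le s$, and $P_{s-1}=P-vv^*/Q$. We call $\rho_s$ the *overlap*.

By (A.1) and (A.3),
$$Q=s+O_*(\sqrt s),\qquad Q^{-1}=s^{-1}+O_*(s^{-3/2}). \tag{B.1}$$
Put $\xi=Q/s-1$. Then $|\log(1+\xi)-\xi+\xi^2/2|\le|\xi|^3\max(1,s/Q)$ and $e^{|X|}\le2\max(Q/s,s/Q)$. Using (A.2), we obtain
$$\begin{gathered}\mathbb EX=O(\iota_s+s^{-3/2}),\qquad\mathbb EXX'=\frac{\rho_s}s+O(\iota_s+\iota_s'+s^{-3/2}),\\ \mathbb E|X|^3e^{4q|X|}\le Cs^{-3/2}.\end{gathered} \tag{B.2}$$
The second formula includes the case $w=z$, where $\rho_s=1$.

It follows that $\mathbb Ee^{\pm4qX}\le1+C/s$. This proves part (i), for $\Delta_j$ and also for every partial sum within a block. The statements about $\Delta_*$ follow from (A.1) and (A.3).

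*Delocalization.* From the formula for $P_{s-1}$,
$$I_{s-1}=I_s(1-\tilde\eta_s),\qquad\tilde\eta_s:=\frac1{I_s}\Big(\frac2Q\sum_kP_{kk}|v_k|^2-\frac1{Q^2}\sum_k|v_k|^4\Big).$$
Each $|v_k|^2$ is a nonnegative quadratic form with trace $P_{kk}$. Hence, by (B.1),
$$\tilde\eta_s=O_*(1/s),\qquad\mathbb E\tilde\eta_s=2/s+O(s^{-3/2}). \tag{B.3}$$

*The logistic equation.* We claim that
$$\rho_{s-1}=\rho_s-\rho_s(1-\rho_s)\eta_s,\qquad\eta_s=O_*(1/s),\qquad\mathbb E\eta_s=1/s+O(s^{-3/2}). \tag{B.4}$$
The errors must be proportional to both $\rho_s$ and $1-\rho_s$, so we estimate them twice. The increment of $\tau$ is $-Y_1-Y_2+Y_3$, where
$$Y_1=\frac{v^*P'v}Q,\qquad Y_2=\frac{v'^*Pv'}{Q'},\qquad Y_3=\frac{|v^*v'|^2}{QQ'}.$$
Let
$$R:=-\Big(Y_1-\frac\tau s\Big)-\Big(Y_2-\frac\tau s\Big)+\Big(Y_3-\frac{\gamma^2\tau^2}{s^2}\Big).$$

For the first estimate, the numerators of $Y_1$ and $Y_2$ are nonnegative forms with trace $\tau$. By (A.1), $v^*v'=\gamma\tau+O_*(\sqrt\tau)$. Since $\tau\le s$, this gives $Y_3=\gamma^2\tau^2/s^2+O_*(\tau s^{-3/2})$. Thus $R=O_*(\tau/s)$ and $\mathbb ER=O(\tau s^{-3/2})$.

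For the second estimate, put $D:=s-\gamma\tau$, so that $s-\tau\le D\le s(1-\rho_s)$. The numerators of $1-Y_1$ and $1-Y_2$ are nonnegative forms with trace $s-\tau$. With $\mathbf e:=v'-v$,
$$1-Y_3=\frac{Q\|\mathbf e\|^2-|v^*\mathbf e|^2}{QQ'}.$$
Here $\|\mathbf e\|^2$ is a nonnegative form with trace $2D$, and $v^*\mathbf e=-D+O_*(\sqrt D)$. Therefore
$$1-Y_3=\frac{\|\mathbf e\|^2}s-\frac{D^2}{s^2}+O_*(Ds^{-3/2}).$$
The first two terms have mean $2D/s-D^2/s^2=1-\gamma^2\tau^2/s^2$. Thus $R=O_*(D/s)$ and $\mathbb ER=O(Ds^{-3/2})$.

Now $\gamma^2\min(\tau,D)\le2s\rho_s(1-\rho_s)$, and by the definition of $R$,
$$\rho_{s-1}-\rho_s=\frac{-\rho_s(1-\rho_s)+\gamma^2R}{s-1}.$$
This proves (B.4). If $\rho_s=0$, then $\rho_{s-1}=0$ and we set $\eta_s=1/s$.

*The regular events.* Call block $j$ *good for* $\eta$ if
$$\max_{s_j\le s'<s_{j-1}}\Big|\sum_{s'<s\le s_{j-1}}\Big(\eta_s-\frac1s\Big)\Big|\le s_j^{-1/4}\qquad\text{and}\qquad\sum_{s_j<s\le s_{j-1}}\eta_s^2\le s_j^{-1/2}.$$
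Define goodness for $\tilde\eta$ in the same way, with $2/s$ in place of $1/s$. Let $\mathcal R_j(\mathbf z)$ be the event that blocks $1,\dots,j$ are good for $\tilde\eta$ at each point of $\mathbf z$, and also for $\eta$ when $\mathbf z$ is a pair.

Condition on $\mathcal F_{j-1}$. By (B.3), (B.4) and the Burkholder–Doob inequality, the maximum above has $L^{4p}$ norm at most $Cs_j^{-1/2}$. The sum of squares has $L^{2p}$ norm at most $C/s_j$. Markov's inequality proves part (ii).

On a good block we have $|\eta_s|\le1/2$. If $\gamma>0$, then (B.4) gives
$$\log\frac{1-\rho_{s-1}}{\rho_{s-1}}-\log\frac{1-\rho_s}{\rho_s}=\log\frac{1+\rho_s\eta_s}{1-(1-\rho_s)\eta_s}=\eta_s+O(\eta_s^2).$$
Initially $\rho_n=\gamma^2$ and $I_n=n$, and $\sum_js_j^{-1/4}\le C$. So on $\mathcal R_j$, for all $s\ge s_j$, the ratio $(1-\rho_s)/\rho_s$ is comparable to $nd^2/(s\gamma^2)$, and $I_s\le Cs^2/n$. Using $\rho_s\le\gamma^2$, we conclude that
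$$\iota_s,\iota_s'\le\frac Cn,\qquad\rho_s\le\frac{Cs}{nd^2},\qquad1-\rho_s\le\frac{Cnd^2}s. \tag{B.5}$$
The last two bounds are trivial if $\gamma=0$, and they are omitted for a single point. Let $\mathcal T_s\in\mathcal G_s$ be the event (B.5).

*Proof of (iii).* The ratio $(X-X')/(Q-Q')$ lies between $1/Q$ and $1/Q'$, so it equals $s^{-1}+O_*(s^{-3/2})$. The form $Q-Q'$ is centered. On $\mathcal T_s$ we have $\|\Pi-\Pi'\|_{\mathrm{HS}}^2=2s(1-\rho_s)\le Cnd^2$, so that
$$X-X'=O_*(d\sqrt n/s),\qquad\mathbb E(X-X')=O(d\sqrt n\,s^{-3/2}).$$
By Burkholder's inequality, the sum of $(X_s-X_s')\mathbf 1_{\mathcal T_s}$ over block $j$ has conditional $L^p$ norm at most $Cd\sqrt{n/s_j}\le Ce^{(j-b)/2}$. On $\mathcal R_j$ this sum equals $\Delta_j(z)-\Delta_j(w)$. Part (iii) follows from Markov's inequality and (ii).

*Proof of (iv).* We use Lindeberg's replacement argument. Regard $X_s$ as a vector indexed by $\mathbf z$. For $s_j\le s\le s_{j-1}$, put
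$$S_s:=\sum_{s<s'\le s_{j-1}}X_{s'},\qquad t_s:=\sum_{s_j<s'\le s}\frac1{s'},\qquad F_s(x):=\mathbb EF(x+\sqrt{t_s}\,g).$$
Then $F_s(x)=\mathbb EF_{s-1}(x+g/\sqrt s)$. The derivatives of $F_s$ up to order three are bounded by $Ce^{q|x|_1}$. Taylor's formula and (B.2) give
$$\big|\mathbb E[F_{s-1}(S_s+X_s)\mid\mathcal G_s]-F_s(S_s)\big|\le Ce^{q|S_s|_1}\Big(s^{-3/2}+\frac{e^b}n+\frac1s\mathbf 1_{\mathcal T_s^c}\Big).$$
We have $\mathbb E_{j-1}e^{2q|S_s|_1}\le C$ and $\mathcal T_s^c\subset\mathcal R_j^c$. On $\mathcal R_{j-1}$, summing over the block and using (ii) therefore gives a total error of at most $C(s_j^{-1/2}+e^{b-j})$. Replacing $t_{s_{j-1}}=1+O(1/s_j)$ by $1$ costs $C/s_j$. Inserting $\mathbf 1_{\mathcal R_j}$ costs $Cs_j^{-p/2}$. This proves (iv). ∎

## Appendix C. Barrier estimates under the exponential weight

This appendix proves Lemma 2.3. We work on $\mathcal R_i$. For a standard real Gaussian $g$, write $\mathsf G\phi(x):=\mathbb E\phi(x+g)$. Put
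$$\epsilon_l:=e^{b-i-l}+s_{i+l}^{-1/2},\qquad1\le l\le N,$$
and note that $s_{i+l}\ge Ke^{N-l}/2$.

Suppose that $|\phi_z^{(\mu)}(W_{l-1}(z)+u)|\le B_z\langle u\rangle^4$ for $0\le\mu\le3$ and all $u$. Since $\mathbb E[e^{\theta g-\theta^2/2}\phi(x+\theta-g)]=\mathsf G\phi(x)$, Lemma 2.2(iv) gives, on $\mathcal R_{i+l-1}$,
$$\Big|\mathbb E_{i+l-1}\Big[\Lambda_{i+l-1,i+l}\mathbf 1_{\mathcal R_{i+l}}\prod_z\phi_z(W_l(z))\Big]-\prod_z\mathsf G\phi_z(W_{l-1}(z))\Big|\le C\epsilon_l\prod_zB_z. \tag{C.1}$$
In both parts we split the expectation according to
$$1=\mathbf 1_{\mathcal R_j}+\sum_{l=1}^N\mathbf 1_{\mathcal R_{i+l-1}\setminus\mathcal R_{i+l}}. \tag{C.2}$$

*Proof of (a).* Let $\phi_z(x)=\langle x/\sqrt{N+1}\rangle^{\alpha_z}$. For $\mu\le3$ we have $|\phi_z^{(\mu)}(x+u)|\le C\phi_z(x)\langle u\rangle^4$. Taylor's formula gives $\mathsf G\phi_z\le(1+C/(N+1))\phi_z$. Set
$$p_l:=\mathbb E_i\Big[\Lambda_{i,i+l}\mathbf 1_{\mathcal R_{i+l}}\prod_z\phi_z(W_l(z))\Big].$$
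By (C.1), $p_l\le(1+C\epsilon_l+C/(N+1))\,p_{l-1}$. Since $\sum\epsilon_l\le C$, all $p_l$ are at most $Cp_0$. By (2.5), the $l$-th term of the sum in (C.2) contributes at most $Cs_{i+l}^{-4}p_{l-1}$. Hence
$$\mathbb E_i\Big[\Lambda_{i,j}\prod_z\phi_z(W_N(z))\Big]\le C\prod_z\phi_z(x_z).$$
Returning from $\phi_z$ to $\langle\cdot\rangle^{\alpha_z}$ loses at most $(N+1)^2$ for each point. This proves (a).

*Proof of (b).* Define $\phi_N:=\omega\,\chi(\cdot-h_N)$ and $\phi_l:=\chi(\cdot-h_l)\,\mathsf G\phi_{l+1}$ for $l<N$, so that $U=\phi_0$. For $0\le\mu\le3$,
$$|\phi_l^{(\mu)}(x)|\le\frac{C(a+l)^2\langle x\rangle}{(N-l+1)^{3/2}},\qquad|\phi_l^{(\mu)}(x)|\le C(N-l+1)^2\langle x\rangle^{-4}. \tag{C.3}$$
For $\mu=0$, the first bound follows from (A.5), because $f_N(l+l')\le l+f_{N-l}(l')$. The second follows from (1.4). For $\mu\ge1$, differentiate the Gaussian density in $\mathsf G\phi_{l+1}$ and use the case $\mu=0$. In particular, $\prod_zU(x_z)\le C\mathsf B$.

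Let
$$\begin{aligned}Y_l&:=\Lambda_{i,i+l}\mathbf 1_{\mathcal R_{i+l}}\prod_z\prod_{l'\le l}\chi(W_{l'}(z)-h_{l'}),\\ D_l&:=\mathbb E_i\Big[\Lambda_{i,i+l}\mathbf 1_{\mathcal R_{i+l}}\prod_z\Big(\phi_l(W_l(z))\prod_{l'<l}\chi(W_{l'}(z)-h_{l'})\Big)\Big].\end{aligned}$$
Then $D_0=\prod_zU(x_z)$, while $D_N$ is the contribution of $\mathcal R_j$ to the expectation in (b).

Let $E_l$ be the sum of $|D_l-D_{l-1}|$ and the contribution of the $l$-th term of the sum in (C.2). The error in (b) is at most $\sum_lE_l$. If $\psi_l$ denotes either of the right-hand sides in (C.3), then
$$E_l\le C\epsilon_l\,\mathbb E_i\Big[Y_{l-1}\prod_z\psi_l(W_{l-1}(z))\Big]. \tag{C.4}$$
For $|D_l-D_{l-1}|$, this is (C.1). For the other term, (2.5) gives the bound $Cs_{i+l}^{-4}\,\mathbb E_i[Y_{l-1}\prod_z\langle W_{l-1}(z)\rangle^{-4}]$, which is smaller because $s_{i+l}\ge N-l+1$.

For $l\le N/2$, use the first bound in (C.3) and part (a). We obtain $E_l\le C\epsilon_ll^8\,\mathsf B$, and so
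$$\sum_{l\le N/2}E_l\le C\big(e^{b-i}+K^{-1/2}\big)\mathsf B. \tag{C.5}$$

For $l>N/2$ we use a bootstrap. Let $\mathsf A$ be the least constant such that the conditional expectation in (b), with $\omega=\langle\cdot\rangle^{-4}$, is at most $\mathsf A\mathsf B$ for all admissible $\mathbf z,i,j,a,h$ and $x_z$. By (a), the ratio of that expectation to $\mathsf B$ is at most $C(N+1)^7$. Thus $\mathsf A$ is finite for each $n$.

For $l'\le l-1$ we have $f_N(l')\le N-l+1+f_{l-1}(l')$. So the barrier up to time $l-1$ is admissible with parameter $a+N-l+1$. The second bound in (C.3) and the definition of $\mathsf A$ give $E_l\le C\mathsf A\,\epsilon_l(N-l+1)^8\,\mathsf B$. Therefore
$$\sum_{l>N/2}E_l\le C\mathsf A\big(e^{b-i}e^{-N/4}+K^{-1/2}\big)\mathsf B. \tag{C.6}$$

Choose constants $N_0$ and $K_0$ so that the right side of (C.6) is at most $\mathsf A\mathsf B/2$ whenever $N\ge N_0$ and $K\ge K_0$. Then
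$$\mathsf A\le\max\{C(N_0+1)^7,\ C+\mathsf A/2\},$$
and hence $\mathsf A\le C$. Inserting this into (C.6) and adding (C.5) proves (b). ∎
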